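\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bS}{\mathbf S}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\boldpoint}[1]{\smallskip\par\noindent\textbf{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Meromorphic differentials and positive polygons]{Meromorphic differentials and\\ positive polygons in flag manifolds}
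\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every split real simple group and every punctured Riemann surface, we show that the Stokes data of the Hitchin section with irregular poles are totally positive. With the principal parts fixed, and with a lower bound on the pole order when the surface is the plane, this gives a homeomorphism from the Hitchin base onto a space of positive polygons in the flag manifold. That space is a connected component of the real wild character variety. The poles may be ramified and may have several slopes. In particular we obtain Hitchin parameterizations of the Fock--Goncharov spaces of surfaces with marked boundary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivating problem}
Let $G$ be a split real simple group of adjoint type and rank $r$. On a closed Riemann surface, Hitchin \cite{Hit} associated an equivariant harmonic map into the symmetric space $G/K$ to each tuple $q=(q_1,\dots,q_r)$ of holomorphic differentials. He showed that the holonomies fill out a component of the character variety. Labourie \cite{Lab} and Fock--Goncharov \cite{FG} later found the geometric meaning of this component: its points have totally positive boundary curves in the flag manifold.

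The positive side of this correspondence also makes sense for surfaces with marked points on the boundary \cite{FG}. There the differentials should have poles of high order, and the boundary curve should be replaced by Stokes data. Dumas and Wolf \cite{DW} proved that polynomial cubic differentials correspond to convex polygons in $\R\mathbb P^2$. They proposed that these polygons be understood as a Hitchin component for irregular Higgs bundles, and they asked for an extension to higher rank. We construct and identify such components for all split groups and all punctured surfaces.

\subsection*{Main theorem}
Let $X$ be a compact Riemann surface with a nonempty finite set of punctures removed. Near a puncture, in a coordinate $z$ that tends to $\infty$, a meromorphic tuple $q$ consists of the invariant polynomials of a multivalued $1$-form $\lambda$ with values in a Cartan subalgebra. We call $q$ \emph{wild} if, at each puncture and for each root $\alpha$,
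\begin{equation}\label{eq:wild}
\alpha(\lambda)=(c_\alpha+o(1))\,z^{a_\alpha-1}dz,\qquad c_\alpha\neq0,\quad a_\alpha>0 .
\end{equation}
The rational numbers $a_\alpha$ are the \emph{slopes}. When $X\neq\C$, every wild tuple is called \emph{admissible}. When $X=\C$, admissibility means that the slopes are all equal and greater than $1$, or else are all at least $2^{\dim G}$.

A wild tuple $q_0$ determines two spaces, defined in Sections \ref{sec:diff} and \ref{sec:poly}. The first, $\cH(q_0)$, consists of the tuples with the same principal parts as $q_0$. For the second, the Stokes directions of $q_0$ divide the ends of the universal cover $\tX$ into sectors. A \emph{polygon} is a representation $\pi_1X\to G$ together with an equivariant choice of a flag for each sector, where neighboring flags have the relative position prescribed by $q_0$. It is \emph{positive} if each finite set of its flags, in cyclic order, is a limit of positive tuples. Let $\cP(q_0)$ be the space of positive polygons modulo $G$.

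We call a harmonic map whose Higgs bundle lies in the Hitchin section a \emph{Hitchin map}.

\begin{bigthm}\label{thm:A}
Every wild tuple $q$ has a Hitchin map $\tX\to G/K$, unique up to $G$, and this map is asymptotic to a positive polygon $\bS(q)$. If $q_0$ is admissible, then
$$\bS:\cH(q_0)\to\cP(q_0)$$
is a homeomorphism, and $\cP(q_0)$ is a connected component of the space of all polygons of the same type modulo $G$.
\end{bigthm}

Suppose that $q_0$ has only a quadratic term, with a pole of order $m_p+2$ at each puncture $p$. There are then $m_p$ sectors at $p$, and neighboring flags are transverse. This case reads as follows.

\begin{bigcor}\label{cor:B}
Let $\Sigma$ be a compact oriented surface with nonempty boundary and at least one marked point on each boundary circle, and at least three if $\Sigma$ is a disk. Choose a punctured Riemann surface structure on its interior, and a quadratic differential with poles of the corresponding orders. Then Hitchin's construction identifies a real affine space of meromorphic differentials with the Fock--Goncharov space of positive framed $G$-local systems on $\Sigma$.
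\end{bigcor}

For $G=\mathrm{PGL}_3\R$ and a polynomial cubic differential of degree $d\geq1$, the space $\cP(q_0)$ consists of the labeled convex $(d+3)$-gons. The theorem of \cite{DW} sets the quadratic differential to zero and lets the principal part vary, in analogy with the Labourie--Loftin parameterization. Theorem \ref{thm:A} is the analogue of Hitchin's parameterization. On closed surfaces only the latter survives in higher rank \cite{SS1}.

The method also gives a result that needs no condition at infinity.

\begin{bigthm}\label{thm:C}
Let $Y$ be any open Riemann surface with nonabelian fundamental group. Every holomorphic tuple on $Y$ whose discriminant is not identically zero has a Hitchin map with discrete and faithful holonomy.
\end{bigthm}

\subsection*{Positivity}
An affine sphere is convex, so the polygons in \cite{DW} are convex from the start. No such surface is available in higher rank. Deforming to a Fuchsian example does not work directly either, since a general wild tuple cannot be deformed to a Fuchsian one without changing its Stokes directions.

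We change the surface instead. Far out on a ray in each sector we insert a new pole with a Fuchsian leading term. Its strength is chosen so that the harmonic map keeps moving in the same Weyl chamber all the way into the pole. The new tuple can be deformed to a Fuchsian one, so its polygon is positive. As the new poles recede, the flags reached by the rays converge to the original flags.

\subsection*{From polygons to differentials}
A polygon determines a model map, assembled from flats. If no harmonic map stays a bounded distance from the model, then some Busemann function is almost harmonic along the model. This forces the polygon to move in and out of transversality with a fixed flag too often, which positivity forbids. We then show that the polygons whose harmonic maps are Hitchin maps form an open and closed subset of the connected space $\cP(q_0)$.

\subsection*{Related work}
In rank one the correspondence goes back to Han--Tam--Treibergs--Wan \cite{HTTW} and Gupta \cite{Gup}. Nie \cite{Nie} extended \cite{DW} to meromorphic cubic differentials. Tamburelli--Wolf \cite{TW} and Evans \cite{Ev} treated polynomial cyclic Higgs bundles for $\mathrm{Sp}_4\R$ and $G_2$. Guest--Its--Lin \cite{GIL} computed Stokes data of rotationally symmetric solutions. The relation between Stokes data and Fock--Goncharov coordinates is developed in \cite{GMN,GK}. Riestenberg--Smillie \cite{RS} constructed harmonic extensions of positive quasisymmetric curves.

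For complex groups, wild nonabelian Hodge theory is due to Sabbah \cite{Sab}, Biquard--Boalch \cite{BB} and Mochizuki \cite{Moc}. It does not say which Stokes data come from the Hitchin section. For $\mathrm{SL}_n\R$, existence and uniqueness of the Hitchin map are due to Li--Mochizuki \cite{LM}, as is existence in the setting of Theorem \ref{thm:C}. Section \ref{sec:hitchin} follows their method, and exponential estimates of the kind used there appear in \cite{MS,SS2}. Our oscillation bound, Lemma \ref{lem:osc}, is a version for all split groups of a finiteness theorem of Saldanha--Shapiro--Shapiro \cite{SSS}.

\section{Meromorphic differentials}\label{sec:diff}

Throughout, $G$ is the full group of real points of the adjoint group. We write $\mathfrak g=\fk\oplus\fp$ for the Cartan decomposition and $o\in G/K$ for the base point. Fix a Cartan subalgebra $\fa\subset\fp$ with Weyl group $W$, and put $A=\exp\fa$ and $M=Z_K(\fa)$. A Weyl chamber $\fc$ determines a Borel subgroup $B_\fc=MAN_\fc$, which we regard as a flag. The flags of the standard chamber and its opposite are $B^+$ and $B^-$. Let $n$ be the number of positive roots.

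Let $I=(I_1,\dots,I_r)$ be basic invariant polynomials, of degrees $d_1=2,d_2,\dots,d_r$. A \emph{tuple} consists of holomorphic differentials $q_j$ of degree $d_j$. If $q$ is wild, then on the universal cover of each end $q=I(\lambda)$, where $\lambda$ is a convergent Puiseux series with values in $\fa_\C$ that satisfies \eqref{eq:wild}. Continuation around the puncture replaces $\lambda$ by $w\lambda$ for some $w\in W$. We write $\Lambda$ for a primitive of $\lambda$ and $\varphi=\arg z\in\R$.

A direction $\varphi$ is \emph{singular} if $\re(c_\alpha e^{ia_\alpha\varphi})=0$ for some root $\alpha$. Far out on a nonsingular ray, both $\re\Lambda$ and its radial derivative lie in an open chamber $\fc(\varphi)$. This chamber is locally constant, and $\fc(\varphi+2\pi)=w\fc(\varphi)$.

Fix a wild tuple $q_0=I(\lambda_0)$. We define $\cH(q_0)$ to be the set of tuples that at each puncture can be written as $I(\lambda)$ with
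\begin{equation}\label{eq:principal}
\lambda=\lambda_0+(it+o(1))\,dz/z\qquad\text{for some }t\in\fa .
\end{equation}
Equivalently, $\re(\Lambda-\Lambda_0)$ is bounded on sectors. These tuples have the same chambers $\fc(\varphi)$ as $q_0$, and they lie in a finite-dimensional space of meromorphic tuples.

If there is a single slope $a$, so that $\lambda_0=(c+o(1))z^{a-1}dz$ with $c$ regular, then \eqref{eq:principal} is equivalent to
$$q_j-q_{0,j}=\big(dI_j(c)(it)+o(1)\big)z^{(a-1)(d_j-1)-1}dz^{d_j}.$$
So $\cH(q_0)$ is a real affine space when each puncture has a single slope.

\begin{lem}\label{lem:uniform}
If $q^k\to q$ in $\cH(q_0)$, then $\lambda^k-\lambda_0=O(|dz/z|)$ on a fixed neighborhood of each puncture, uniformly in $k$.
\end{lem}

\begin{proof}
The discriminants $\prod_\alpha\alpha(\lambda^k)$ converge in a finite-dimensional space and have the same leading term. So they have no zeros in some fixed region $|z|\geq r_0$. On a finite cover of this region, $z(\lambda^k-\lambda_0)/dz$ is holomorphic, also at infinity, and it is uniformly bounded on $|z|=r_0$. Apply the maximum principle.
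\end{proof}

We call a quantity on a sector \emph{negligible} if it and all its derivatives decay faster than every power of $|z|$.

\section{Positive polygons}\label{sec:poly}

\subsection{Total positivity}
We recall some facts from \cite{Lus} and \cite[Secs.~5--8]{FG}. Let $N$ be the unipotent radical of $B^+$. Let $x_i(t)\in N$ be the simple root subgroups, and let $\chi_i:N\to\R$ be the homomorphisms with $\chi_i(x_j(t))=\delta_{ij}t$.

The monoid $U_{\geq0}$ generated by the $x_i(t)$ with $t\geq0$ is closed, and $(\chi_1,\dots,\chi_r)$ is proper on it. It is the disjoint union of cells $U_w$, $w\in W$. The cell $U_w$ is parameterized by the products of the $x_i(t)$, $t>0$, along any reduced word for $w$. It is open in the set of $u\in N$ for which $(B^-,uB^-)$ has relative position $w$. Write $U_{>0}=U_{w_0}$, where $w_0$ is the longest element.

We call a word \emph{full} if it contains every letter, and \emph{long} if it contains a reduced word for $w_0$ as a subword. A concatenation of $n$ full words is long. A product of elements $x_i(t)$ with $t>0$ lies in $U_{>0}$ exactly when its word is long.

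A tuple of flags is \emph{positive} if it has the form
\begin{equation}\label{eq:form}
g\,(B^+,\ B^-,\ u_1B^-,\ \dots,\ u_1\cdots u_mB^-)
\end{equation}
with $g\in G$ and all $u_j\in U_{>0}$. This condition is open, dihedrally invariant, and inherited by subtuples. It can be checked on the pairs of adjacent triangles of any triangulation. A \emph{frame} for a transverse pair of flags is an element of $G$ that carries $(B^+,B^-)$ to the pair. If $g,g'$ are frames for the same pair and $u,u'\in U_{>0}$, then $(gB^+,g'u'^{-1}B^-,gB^-,guB^-)$ is positive if and only if $g^{-1}g'\in A$.

A limit of positive tuples is \emph{nonnegative}. We call a tuple \emph{tame} if it is obtained from \eqref{eq:form}, with all $u_j\in U_{\geq0}$, by deleting the first flag.

\begin{lem}\label{lem:tame}
\textup{(i)} If $(E,F_0,\dots,F_m)$ is nonnegative and $E$ is transverse to every $F_j$, then this tuple has the form \eqref{eq:form} with $u_j\in U_{\geq0}$.

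\textup{(ii)} If $(F_0,\dots,F_m)$ is nonnegative and $F_0$ is transverse to $F_m$, then it is tame.
\end{lem}

\begin{proof}
(i) After adjusting by $A$ and passing to a subsequence, the elements $g$ of the approximating tuples converge. Their increments $u_j$ then converge by transversality, and $U_{\geq0}$ is closed.

(ii) We may assume that the approximating tuples begin at $B^-$, end at $B^+$, and otherwise lie in $U_{>0}B^-$. They remain positive when a fixed flag $E\in U_{>0}^{-1}B^-$ is put in front. In a fixed frame for $(E,B^-)$, the product of their increments is a fixed element $u_*\in U_{>0}$. The increments are therefore bounded, and subconverge.
\end{proof}

\subsection{Oscillation}
A path of flags is \emph{monotone relative to $E$} if it has the form $gu(t)B^-$, where $gB^+=E$ and $u(t)\in N$ is obtained by finitely many successive right multiplications by $x_i(\tau)$, with $\tau$ increasing from $0$.

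Each piece of such a path runs along an \emph{$i$-circle}, that is, a fiber of the projection to the $i$-th minimal parabolic quotient. The choice of $g$ orients the $i$-circles continuously on the set of flags transverse to $E$. Other choices of $g$ reverse these orientations for an arbitrary set of indices $i$. Thus monotonicity says that all pieces of the same type have the same orientation. It follows that a connected path which is transverse to both $E$ and $E'$ is monotone relative to $E$ if and only if it is monotone relative to $E'$.

\begin{lem}\label{lem:osc}
Let $\gamma$ be a monotone path and let $E$ be any flag. One can delete fewer than $2^n$ closed subpaths from $\gamma$, none of which has a full word, so that each remaining piece is monotone relative to $E$.
\end{lem}

\begin{proof}
Suppose that $u(t)B^-$ is monotone relative to $B^+$, and let $E'=x_i(\tau)s_iB^+$ be an adjacent flag, where $s_i$ is the simple reflection. Then $uB^-$ is transverse to $E'$ if and only if $\chi_i(u)\neq\tau$. The function $\chi_i(u(t))$ is nondecreasing, and strictly increasing on pieces of type $i$. So transversality fails on at most one subpath, which omits the letter $i$. The parts before and after it are monotone relative to $E'$. Now join $B^+$ to $E$ by a gallery of length at most $n$ and repeat.
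\end{proof}

\subsection{Spaces of polygons}
Fix a wild tuple $q_0$. The lifts to $\tX$ of the nonsingular rays are cyclically ordered. We call a component of the preimage of an end of $X$ a \emph{lifted end}.

A \emph{polygon} is a representation $\rho:\pi_1X\to G$ with an equivariant map $F$ from the lifted rays to flags, such that
$$(F(\varphi),F(\varphi'))\in G\cdot(B_{\fc(\varphi)},B_{\fc(\varphi')})$$
whenever $\varphi,\varphi'$ lie in the same lifted end and at most one singular direction separates them. Polygons have the topology of pointwise convergence. A polygon is \emph{positive} if all its finite cyclically ordered tuples are nonnegative. This is a closed condition.

An interval of directions has a \emph{word}, obtained by concatenating reduced words for the relative positions of its successive chambers. If $a$ is the least slope, then every interval of length greater than $\pi/a$ is full. Indeed its chambers cross every wall, whereas the chambers of a gallery that omits a letter share a common ray. Since the word is periodic, one turn around a puncture is also full. Note that a tame arc which contains a long interval has transverse ends.

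\begin{lem}\label{lem:transverse}
Let $q_0$ be admissible and let $F$ be a positive polygon.
\begin{enumerate}
\item[(i)] Each lifted end contains a long interval whose end flags are transverse.
\item[(ii)] If $X\neq\C$, then every bounded interval is tame, and flags in different lifted ends are transverse.
\item[(iii)] Suppose that $X\neq\C$, or that all slopes are at least $2^{\dim G}$. For every flag $E$, each lifted end contains a full interval all of whose flags are transverse to $E$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If there is a single slope $a$, an interval of length $\pi/a$ crosses each wall once. Its word is a reduced word for $w_0$, so its ends are transverse.

Otherwise there are $2^n$ consecutive long intervals. Choose $E$ transverse to all their flags, and approximate these flags by positive tuples. Each approximating tuple lies on a monotone path. By Lemma \ref{lem:osc}, two consecutive endpoints of our intervals lie on a single piece that is monotone relative to $E$. After passing to a subsequence, Lemma \ref{lem:tame}(i) shows that one of the intervals is tame. Its ends are then transverse.

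(ii) By Lemma \ref{lem:tame}(ii), both arcs bounded by a transverse pair are tame. By (i) and equivariance, every half-line of directions contains a transverse pair. Hence every arc whose complement contains a half-line is tame. This applies to bounded intervals. It also applies to an arc between different lifted ends, and such an arc contains a long interval.

(iii) There is a tame interval made of $2^{n+1}$ full intervals. For $X\neq\C$ this follows from (ii). For $X=\C$, it is contained in one of the two arcs bounded by a transverse pair. This interval lies on a monotone path with the same word. Each subpath deleted in Lemma \ref{lem:osc} meets at most two of the full intervals, so one of them is untouched.
\end{proof}

\begin{prop}\label{prop:connected}
If $q_0$ is admissible, then $\cP(q_0)$ is connected, and it is open and closed in the space of polygons modulo $G$.
\end{prop}

\begin{proof}
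First let $X\neq\C$. Regard $X$ as a bordered surface, mark one nonsingular direction on each boundary circle, triangulate with these vertices, and lift to $\tX$. An interior edge joins different lifted ends, and a triangle has at most one boundary side.

Consider a triangle with a boundary side. By Lemmas \ref{lem:transverse}(ii) and \ref{lem:tame}(i), the opposite flag and the flags along that side have the form \eqref{eq:form}, with $u_j\in U_{w_j}$ for the prescribed relative positions $w_j$. The other triangles have this form with a single increment in $U_{>0}$. In both cases $\chi_i(u_1\cdots u_m)>0$ for all $i$, and we use $A$ to make these numbers equal to $1$. The normalized increments range over a cell.

The normalization determines $g$, and hence a frame for each interior side, continuously. We orient the edges and arrange that a frame $g'$ has its triangle in the closure of $g'U_{>0}^{\pm1}B^-$, where the sign records the side of the edge. The two frames of an interior edge then differ by an element of $A$, since this holds for the approximating positive tuples.

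Conversely, choose normalized increments for the triangles of $X$ and elements of $A$ for its interior edges. These data develop to a polygon, unique up to $G$. It is positive, as one sees by perturbing the increments into $U_{>0}$. Thus $\cP(q_0)$ is a cell. All the conditions used are open among polygons.

Now let $X=\C$, and cut the polygon along a transverse pair given by Lemma \ref{lem:transverse}(i). Any pair of rays that bounds two long arcs can be used here, provided that it is known to be transverse. We need one pair that works for every positive polygon. With a single slope, take two directions at distance $\pi/a$. Otherwise take two diametrically opposite directions. Each half of the circle contains $2^n$ consecutive long intervals, since $2^{\dim G}-1\geq n2^n$. The proof of Lemma \ref{lem:transverse}(i) gives a transverse pair in one half, so the other half is tame and its ends are transverse.

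Normalize this pair to be $B^\pm$, with the two arcs in the closures of $U_{>0}^{\pm1}B^-$. By the proof of Lemma \ref{lem:tame}(ii), each arc corresponds to a factorization $u_*=u_1\cdots u_m$ of a fixed element, with $u_j\in U_{w_j}$. Any two such factorizations give a positive polygon.

The set of these factorizations is a cell. To see this, recall that braid moves turn a nonreduced word into one with two equal adjacent letters. Braid moves induce homeomorphisms of the positive parameters that preserve the product, and merging $x_i(s)x_i(t)=x_i(s+t)$ is a trivial interval bundle. Thus $\cP(q_0)$ is the continuous image of a cell. The conditions are again open.
\end{proof}

If all neighboring flags are transverse, then all increments lie in $U_{>0}$. In this case $\cP(q_0)$ is the positive space of \cite{FG}, so Corollary \ref{cor:B} follows from Theorem \ref{thm:A}.

\section{Hitchin's equation}\label{sec:hitchin}

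An equivariant harmonic map $f:\tX\to G/K$ gives a holomorphic $K_\C$-bundle on $X$, a Higgs field $\theta=2\partial f$ with values in the associated $\fp_\C$-bundle, and a reduction $h$ to $K$ that solves Hitchin's equation. We call such a reduction \emph{harmonic}. Conversely these data determine $f$ up to $G$.

Choose a principal $\mathfrak{sl}_2$-triple whose semisimple element lies in $\fk_\C$ and whose nilpotent elements $e_{\pm1}$ lie in $\fp_\C$. Let $e_1,\dots,e_r$ be a basis of highest weight vectors. The Hitchin section consists of the $K_\C$-bundle induced from the canonical bundle and the Higgs fields $\theta=e_{-1}+\sum q_je_j$ \cite{Hit}. We choose $I$ so that $I(\theta)=q$.

By Kostant--Rallis \cite{KR}, the $K_\C$-orbits of this slice fill out the regular elements of $\fp_\C$, and the action map is a local biholomorphism. Also $K_\C\times\fa_\C^{\rm reg}$ is a finite cover of the set of regular semisimple elements, with deck group $N_K(\fa)$.

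Where the discriminant is nonzero, the frames in which $\theta=\lambda\in\fa_\C$ therefore define a reduction $h_0$. It is harmonic, and its map is $\exp(\re\Lambda)o$. It plays the role that the \c{T}i\c{t}eica surface plays in \cite{DW}. Any other reduction is $h=h_0e^s$, with $s\in i\fk$.

\begin{prop}\label{prop:estimate}
Let $h=h_0e^s$ be harmonic on the unit disk. Suppose that $|\lambda|\leq L$ and that $|\alpha(\lambda)|\geq\mu>0$ for all roots.
\begin{enumerate}
\item[(i)] On the disk of radius $3/4$ we have $|s|\leq C\log(2+(1+L)/\mu)$.
\item[(ii)] Fix $b$, and suppose that $L\leq\mu^b$ and that $\mu$ is large. On the disk of radius $1/2$ we can write $f=\Phi o$, where $\Phi$ takes values in $G$ and
\begin{equation}\label{eq:frame}
\Phi^{-1}d\Phi=\re\lambda+\Theta .
\end{equation}
Here $s$, $\Theta$ and each of their derivatives are $O(e^{-\sqrt\mu})$.
\end{enumerate}
\end{prop}

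\begin{proof}
(i) Simpson's main estimate \cite{Sim2} (see also \cite{LM}) says that the norm of a harmonic Higgs field is bounded on a smaller disk by a constant times one plus a bound for its eigenvalues. Applied to the adjoint bundle, it gives $|e^{\ad s/2}\lambda|\leq C(1+L)$. The set
$$\{(k,x)\in K_\C\times\fa_\C:\ |\alpha(x)|\geq1\text{ for all }\alpha,\ |\Ad_kx|\leq t\}$$
is compact, by the finite covering property. The maximum of $\|\Ad_k\|$ on it is a semialgebraic function of $t$, so it grows at most polynomially. Apply this to $x=\lambda/\mu$.

(ii) Decompose $\lambda=\sum\lambda_\beta$ according to the eigenvalues $\beta$ of $\ad s$. Pairing the difference of the two Hitchin equations with $s$, as in \cite{Sim1}, gives weakly
$$|s|\,\Delta|s|\geq c\sum_\beta|\lambda_\beta|^2\beta(e^\beta-1)\geq c\,\frac{|[s,\lambda]|^2}{1+C|s|}.$$
Since $\fk_\C$ is orthogonal to $\fa_\C$, we have $|[s,\lambda]|\geq\mu|s|$. With (i) this gives $\Delta|s|\geq c\mu^2|s|/\log\mu$. The maximum principle yields $|s|\leq e^{-c\mu/\sqrt{\log\mu}}$ on the disk of radius $2/3$.

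Interior estimates on disks of radius $1/L$ bound the derivatives, at the cost of powers of $L$. Finally, correct a frame in which $\theta=\lambda$ by $e^{-s/2}$ to make it unitary. The flat connection in this frame has the form \eqref{eq:frame}.
\end{proof}

For a wild tuple, apply (ii) to disks of radius $|z|/2$, rescaled to unit size. Then $\mu\geq c|z|^a$, where $a$ is the least slope. So $s$ and $\Theta$ are negligible.

\begin{thm}\label{thm:exist}
A wild tuple $q$ has a unique harmonic reduction $h$. Suppose that $q^k$ are tuples on open sets which eventually contain each compact subset of $X$, and that $q^k\to q$ locally uniformly. Then any harmonic reductions $h^k$ for $q^k$ converge to $h$ smoothly on compact sets.
\end{thm}

\begin{proof}
The distance between two harmonic reductions for $q$ is subharmonic. It tends to zero at the punctures, because both reductions approach $h_0$. This proves uniqueness.

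By Proposition \ref{prop:estimate}(i), the $h^k$ are locally bounded away from the zeros of the discriminant of $q$. Near such a zero, fix a smooth reduction $h_*$. Simpson's inequality $\Delta\log\operatorname{tr}(h_*^{-1}h^k)\geq-C$ in the adjoint bundle \cite[Lem.~3.1]{Sim1} extends the bound across the zero. Locally bounded harmonic reductions are precompact in $C^\infty$ (see \cite{Don,LM}), and every limit is harmonic for $q$.

For existence, apply this compactness to the solutions of the Dirichlet problem on an exhaustion of $X$. These exist by Donaldson's theorem \cite{Don}, whose heat flow preserves reductions to $K$.
\end{proof}

\section{From differentials to polygons}\label{sec:forward}

Let $f$ be the Hitchin map of a wild tuple. Along a nonsingular ray, Lemma \ref{lem:ode} in the appendix gives a unique flag $F(\varphi)$ such that $\Phi^{-1}F(\varphi)\to B_{\fc(\varphi)}$.

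\begin{prop}\label{prop:flats}
Each direction lies inside a sector on which $f$ is negligibly close to $g\exp(\re\Lambda)o$ for some $g\in G$. On this sector $F(\varphi)=gB_{\fc(\varphi)}$. In particular $F$ is a polygon.
\end{prop}

\begin{proof}
Take a thin sector $[\varphi_-,\varphi_+]$ centered at the given direction, and let $\fc=\fc(\varphi_+)$. From a point $z$ of the sector, follow the spiral $ze^{t(1+i\kappa)}$ to the ray $\varphi_+$, and then follow that ray. Choose $\kappa>0$ small and the sector much thinner than $\kappa$. By \eqref{eq:wild}, the velocity of $\re\Lambda$ along this path lies in $\fc$ when $|z|$ is large.

By Lemma \ref{lem:ode}, $\Phi^{-1}F(\varphi_+)$ is negligibly close to $B_\fc$ on the whole sector. The bounds on derivatives follow from \eqref{eq:frame}. After a negligible change of $\Phi$, we may assume that $\Theta$ takes values in the Lie algebra of $B_\fc$.

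The $\fa$-component of $\Theta$ is now closed, and a negligible gauge transformation removes it. We remove the root components by induction on height. Let $\alpha$ have the least height that still occurs, and put $u=\alpha(\re\Lambda)$. The Maurer--Cartan equation says that $e^u\Theta_\alpha$ is closed. It suffices to find a primitive $e^uy$ with $y$ negligible, since the gauge transformation $\exp(-ye_\alpha)$ then removes $\Theta_\alpha$.

If $\alpha$ is positive on $\fc(\varphi_-)$, integrate from a base point along a fixed circle and then radially outward. Splitting the radial integral at $|z|/2$ shows that $y$ is negligible. If $\alpha$ is negative on $\fc(\varphi_-)$, integrate inward from infinity along the ray $\varphi_-$ and then along the circle through $z$. The function $u$ increases along this path, so $y$ is again negligible.

In the end $\Phi^{-1}d\Phi=\re\lambda$, and so $\Phi=g\exp(\re\Lambda)$.
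\end{proof}

We denote the class of this polygon by $\bS(q)$. The last assertion of Lemma \ref{lem:ode} and Theorem \ref{thm:exist} show that it varies continuously in any family for which \eqref{eq:wild} holds uniformly. By Lemma \ref{lem:uniform}, $\bS$ is continuous on $\cH(q_0)$.

\begin{thm}\label{thm:positive}
The polygon of every wild tuple is positive.
\end{thm}

\begin{proof}
Let $y_\fc\in\fc$ be the vector on which every simple root of $\fc$ equals $1$. It is conjugate to a multiple of $e_{-1}+e_1$, so $I_j(y_\fc)=0$ for $j\geq2$. Call a pole \emph{Fuchsian} if $q_1$ has order greater than $2$ there and $q_j=o(|q_1|^{d_j/2})$ for $j\geq2$. Equivalently, the pole is wild and the leading coefficient of $\lambda$ is a complex multiple of some $y_\fc$.

\boldpoint{Step 1: Fuchsian poles.}
Suppose that there are at least two punctures and that all poles are Fuchsian. The tuples $(q_1,tq_2,\dots,tq_r)$, $0\leq t\leq1$, give a continuous path of polygons of one type. By Proposition \ref{prop:connected}, it suffices to treat $t=0$.

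By uniqueness, $f$ is then a harmonic map into a principal hyperbolic plane $\mathbb H^2\subset G/K$. Away from the zeros of $q_1$, the logarithm $u$ of the ratio of its holomorphic and antiholomorphic energy densities satisfies $\Delta u=c|q_1|\sinh(u/2)$. It tends to $0$ at the punctures and to $+\infty$ at the zeros of $q_1$, which exist for degree reasons. Hence $u>0$, and the holomorphic energy density defines a complete metric.

A harmonic map from a simply connected surface to $\mathbb H^2$ with these properties is an embedding \cite{Wan,WA}. It therefore preserves the weak cyclic order of the ends of disjoint rays. The boundary of the principal plane is a positive circle of flags \cite{FG}, so the polygon is positive.

\boldpoint{Step 2: Inserting poles.}
Now let $q$ be any wild tuple, with least slope $a$. Fix finitely many nonsingular rays in $\tX$. We modify $q$ along each of their images in $X$.

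On the ray $\varphi$, put $x=Re^{i\varphi}$ and $\zeta=e^{-i\varphi}(x-z)$, so that $\zeta>0$ on the part of the ray before $x$. Fix a large integer $m$, let $\ell=R^{1-a/2}$, and define near $x$
$$\lambda'=\lambda+R^{a-1}(\ell/\zeta)^{m+1}\,y_{\fc(\varphi)}\,e^{-i\varphi}dz .$$
Use a cutoff function to interpolate between $I(\lambda')$ and $q$ on the annulus $\delta R\leq|\zeta|\leq2\delta R$, with $\delta$ small and fixed. On this annulus $(\ell/\zeta)^{m+1}=O(R^{-(m+1)a/2})$. So $\bar\partial$ of the interpolated tuple is $O(R^{-k})$, where $k$ is as large as we wish if $m$ is large.

Solve the $\bar\partial$-equation on the compact surface, allowing poles of a fixed large order at the original punctures so that the obstruction vanishes. Subtract the solution. Then add to $q_1$ an extremely small multiple of a quadratic differential with poles of very high order at the original punctures.

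The result is a holomorphic tuple $q^R$ on the surface $X^R$ obtained by removing the points $x$. All its poles are Fuchsian. On the region $|z|\leq2R$, the two corrections are smaller than any prescribed negative power of $R$. The local inverse of $I$ loses only a fixed power of $R$ along our rays, and by homogeneity this holds uniformly near $x$. So the corrections change each $\alpha(\lambda')$ there by a factor $1+o(1)$.

\boldpoint{Step 3: Following the rays.}
Let $z$ lie on one of the rays, with $r_0\leq|z|<R$ and $r_0$ large. Consider the disk about $z$ of radius $\varrho=\delta'\min(|z|,|\zeta|)$, where $\delta'$ is small in terms of $m$.

Let $\alpha$ be positive on $\fc(\varphi)$. On this disk, both terms of $\alpha(\lambda')/(e^{-i\varphi}dz)$ lie in a fixed closed subsector of the right half-plane, so they do not cancel. After rescaling the disk, Proposition \ref{prop:estimate}(ii) applies to $q^R$ with
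$$\mu\geq c\,|z|^{a/2}\max\{1,(\ell/|\zeta|)^m\}$$
and with $b$ independent of $R$. Hence $|\Theta^R|\leq Ce^{-\sqrt\mu}/\varrho$. The integral of this bound from radius $r$ to the pole $x$ tends to zero as $r\to\infty$, uniformly in $R$. Moreover, the diagonal term in \eqref{eq:frame} stays in $\fc(\varphi)$ along the ray.

The ray enters $x$ in a nonsingular direction, so it defines a flag $F^R$ of the polygon of $q^R$. By Theorem \ref{thm:exist}, the normalized maps and frames of $q^R$ converge to those of $q$. Lemma \ref{lem:ode} now gives $F^R\to F(\varphi)$.

\boldpoint{Step 4: Cyclic order.}
Extend our rays in $\tX$ to an embedded star. For large $R$, this star, cut off at the new poles, lifts to an embedded star in the universal cover of $X^R$. In both surfaces the cyclic order of its ends is the cyclic order at its center. By Step 1, the flags $F^R$ form a nonnegative tuple. So do their limits.
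\end{proof}

\section{From polygons to differentials}\label{sec:back}

From now on $q_0$ is admissible.

\subsection{Model maps}
Let $P=(\rho,F)$ be a polygon. In a lifted end choose nonsingular directions $\varphi_k$, with $\varphi_{k+m}=\varphi_k+2\pi$, so that at most one singular direction lies between consecutive ones. For $0\leq k<m$ choose $g_k\in G$ with $F(\varphi)=g_kB_{\fc(\varphi)}$ on $[\varphi_k,\varphi_{k+1}]$.

Multiplying successively by elements of $A$, we arrange that $g_{k-1}^{-1}g_k\in MN_{\fc(\varphi_k)}$. Let $\gamma$ be the peripheral element, and let $\dot w\in K$ represent the monodromy $w$. Define
$$g_{k+m}=\rho(\gamma)g_k\dot w^{-1}e^t,$$
with $t\in\fa$ chosen so that the same condition holds for $k=m$. It then holds for all $k$.

Since $\fa=\ker(1-w)\oplus\operatorname{im}(1-w)$, there are $t'\in\ker(1-w)$ and $t''\in\fa$ for which the harmonic function $y_0=\re\Lambda_0+t'\varphi+t''$ satisfies $y_0(e^{2\pi i}z)=wy_0(z)-t$.

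The maps $g_k\exp(y_0)o$ form an equivariant family. Consecutive ones differ negligibly near the ray $\varphi_k$. Patch them there and extend over the compact part of $X$. This gives an equivariant \emph{model map} $f_0$ whose tension field $\tau$ is negligible. For a convergent sequence of polygons, the models can be chosen to converge, with uniform estimates.

By Proposition \ref{prop:flats} and \eqref{eq:principal}, the Hitchin map of any $q\in\cH(q_0)$ lies at bounded distance from the model of its polygon. Conversely, a Hitchin map for $q\in\cH(q_0)$ at bounded distance from the model of $P$ has polygon $P$. Indeed, if $ge^xo$ and $g'e^xo$ stay a bounded distance apart as $x$ leaves all the walls of $\fc$, then $g^{-1}g'\in B_\fc$.

\subsection{Stability}
For $\eta$ in the visual boundary of $G/K$, let $b_\eta$ be its Busemann function.

\begin{lem}\label{lem:stable}
Let $P$ be positive. Let $f$ be a smooth map with integrable tension field at bounded distance from the model of $P$. Then there is no $\eta$ for which $\Hess b_\eta(df,df)$ is integrable on every sector.
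\end{lem}

\begin{proof}
Up to a constant, $b_\eta$ is a nonnegative combination of convex functions $go\mapsto\log|g^{-1}v|$, where $v$ is a highest weight vector of some flag $E$ in an irreducible representation. (The sign ambiguity in the action of $G$ on $v$ is harmless.) If the lemma fails, then for some such $v$ the function $u=\log|v|_f$ has integrable Laplacian on sectors.

Write $F(\varphi)=gB_{\fc(\varphi)}$. By the Bruhat decomposition, $g^{-1}v$ is proportional to an element of $B_{\fc(\varphi)}v_\nu$ for a unique extremal weight $\nu=\nu(\varphi)$.

We claim that $\nu(\varphi)$ is constant. Let $\nu_\pm$ be its values on the two sides of a singular direction, and use the same $g$ on both sides. Both are weights of $g^{-1}v$. So $\nu_--\nu_+$ is a sum of roots that are positive on the chamber of the $+$ side.

The function $u+\nu_-(y_0)$ is bounded below on the sector. It is bounded on closed subsectors of the $-$ side. If $\nu_-\neq\nu_+$, it tends to $+\infty$ on closed subsectors of the $+$ side. Rescale the part of the sector with $R<|z|<2R$ to a fixed domain. There our function is the sum of a harmonic function and a potential that is bounded in $L^1$. Harnack's inequality makes it bounded in $L^1_{\rm loc}$, independently of $R$. This proves the claim.

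If Lemma \ref{lem:transverse}(iii) applies, there is a full interval on which $F$ is transverse to $E$. Then $-\nu$ is dominant for every chamber of this interval, which contradicts fullness.

It remains to treat $X=\C$ with a single slope $a>1$. Let $c$ be the leading coefficient of $\lambda_0$, so that $wc=e^{2\pi ia}c$. For nonsingular $\varphi$, consider $J=[\varphi+\pi/a,\ \varphi+2\pi-\pi/a]$.

The interval $J$ is full. If $a$ is an integer, it contains an interval of length $\pi/a$. Otherwise, suppose that its chambers share a ray $\R_+y$. The end chambers are $-\fc(\varphi)$ and $-w\fc(\varphi)$, so $wy=y$. Since $e^{2\pi ia}\neq1$, it follows that $y\perp c$. But $y$ has positive inner product with $\re(ce^{ia\psi})\in\fc(\psi)$ for nonsingular $\psi\in J$, which is a contradiction.

The arc from $\varphi$ to $\varphi+2\pi-\pi/a$ is tame, so $F(\varphi)$ is transverse to every flag of $J$. By Lemma \ref{lem:tame}(i), after relabeling the chambers we may assume that $\fc(\varphi)$ is standard and that
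$$(F(\varphi),F(\varphi+\pi/a),F(\varphi-\pi/a))=(B^+,B^-,u_*B^-),\qquad\chi_i(u_*)>0\ \text{ for all }i .$$
Since $\fc(\varphi\pm\pi/a)=-\fc(\varphi)$ and $\nu$ is constant, both $v$ and $u_*^{-1}v$ are multiples of $v_\nu$. So $u_*$ fixes $v_\nu$. The component of $u_*v_\nu$ of weight $\nu+\alpha_i$ is $\chi_i(u_*)e_{\alpha_i}v_\nu$, and it must vanish. Thus $\nu$ is dominant for $\fc(\varphi)$. This cannot hold for both $\varphi$ and $\varphi+\pi/a$.
\end{proof}

\subsection{Existence, uniqueness and continuity}

\begin{thm}\label{thm:dirichlet}
For each positive polygon $P$ there is a unique equivariant harmonic map $f_P$ at bounded distance from its model. If $P_k\to P$, then $f_{P_k}\to f_P$ smoothly on compact sets, and the distances to the models are uniformly bounded.
\end{thm}

\begin{proof}
Let $P_k\to P$ and $R_k\to\infty$. Let $f_k$ be the equivariant harmonic map over the region $|z|\leq R_k$ of $X$ that agrees on the boundary with the model $f_{0,k}$ of $P_k$. It exists by \cite{Ham,Cor}. Put $d=d(f_k,f_{0,k})$ and $m_k=\max d$. We claim that $m_k$ is bounded.

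Let $v$ be the unit vector at $f_{0,k}$ that points to $f_k$. Let $S$ be the nonnegative square root of $(\ad v)^2$ on the tangent space. The second variation formula \cite{SY} gives
\begin{align}
\Delta d^2&\geq2\big(|df_k|-|df_{0,k}|\big)^2-2d|\tau|,\label{eq:d2}\\
\Delta d&\geq\langle S\tanh(dS)\,df_{0,k},df_{0,k}\rangle-|\tau|.\label{eq:d1}
\end{align}
The second inequality comes from minimizing the index form over the value of the Jacobi field at $f_k$.

Suppose that $m_k\to\infty$. Since $|\tau|\leq C|z|^{-3}$, the function $d+C/|z|$ is subharmonic on the ends. So $d$ reaches $m_k-O(1)$ on a fixed compact set. As $d$ vanishes on the boundary, integrating \eqref{eq:d2} bounds the energy of $f_k$ on compact sets by $O(m_k)$. The Bochner formula then gives $|df_k|=O(\sqrt{m_k})$ on compact sets.

A subsequence of $f_k$ therefore converges locally uniformly to a single point $\eta$ at infinity. The operator $S\tanh(dS)$ converges to $\Hess b_\eta$. Integrating \eqref{eq:d1} and applying Fatou's lemma, we find that $\Hess b_\eta(df_0,df_0)$ is integrable on sectors. This contradicts Lemma \ref{lem:stable} and proves the claim.

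Applied to a constant sequence, the claim gives existence, by Cheng's interior gradient estimate \cite{Che}.

The distance between two solutions is bounded and subharmonic on the parabolic surface $X$, so it is constant. If it is not zero, the equality case of the second variation formula shows that the geodesics joining the two maps are parallel. They have a common endpoint $\eta$, with $\Hess b_\eta(df,df)=0$. This again contradicts Lemma \ref{lem:stable}.

The claim now gives the uniform bound for $f_{P_k}$, and convergence follows from uniqueness.
\end{proof}

\subsection{The principal part}

\begin{prop}\label{prop:principal}
The differentials of $f_P$ lie in $\cH(q_0)$. If $P_k\to P$, then their discriminants have no zeros outside a fixed compact set.
\end{prop}

\begin{proof}
Work on a disk of radius $\delta|z|$ on which the model is negligibly close to $g\exp(y_0)o$. Write $f_P=ge^ye^so$, with $y\in\fa$ and $s\in\fa^\perp\subset\fp$. Both $y-y_0$ and $s$ are bounded, and $|s|$ is the distance to the flat $gAo$. All constants below are uniform along convergent sequences of polygons.

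In the frame $ge^ye^s$,
$$df_P=\cosh(\ad s)\,dy+\frac{\sinh(\ad s)}{\ad s}\,ds .$$
Put $Q^2=|ds|^2+|[s,dy]|^2$. Consider the Jacobi fields $J$ along the perpendicular from the flat to $f_P$. The quantity $|J'|^2+|[s,J]|^2$ starts at $Q^2$ and changes by a bounded factor. The second variation formula therefore gives
\begin{equation}\label{eq:flatdist}
\Delta|s|^2\geq cQ^2\geq c\min_\alpha|\alpha(dy)|^2\,|s|^2 .
\end{equation}
Since $|s|$ is bounded, $Q$ is bounded in $L^2$ on a smaller disk.

The pairing of $df_P$ with the Killing field of $x\in\fa$ is coclosed, and it equals $\langle x,dy\rangle+O(|s|Q)$. Hence
\begin{equation}\label{eq:y}
\Delta(y-y_0)=\operatorname{div}O(|s|Q).
\end{equation}
By Caccioppoli's inequality, $d(y-y_0)$ is bounded in $L^2$. Let $\mu=|z|^{a-1}$, where $a$ is the least slope. We conclude that $\min_\alpha|\alpha(dy)|\geq c\mu$ outside a set of area $O(\mu^{-2})$.

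Take concentric disks of radii $\kappa/\mu$ and $2\kappa/\mu$, with $\kappa$ a large constant. The exceptional set covers at most a quarter of the inner disk. Let $m$ be the supremum of $|s|^2$ on the outer disk.

If $|s|^2\leq m/2$ on a quarter of the inner disk, the mean value inequality gives $|s|^2\leq7m/8$ at the center. Otherwise \eqref{eq:flatdist} gives $\Delta|s|^2\geq c\mu^2m$ on half of the inner disk, and Green's formula gives the same conclusion. Iterating, we obtain $|s|\leq Ce^{-c|z|^a}$.

By Cheng's estimate and elliptic regularity, all derivatives of $f_P$ grow at most polynomially. By interpolation, $s$ is negligible. Then \eqref{eq:y} gives $d(y-y_0)=O(1/|z|)$.

Thus the Higgs field differs negligibly from $2\partial y=\lambda_0+O(|dz/z|)$. Its invariants are $I(\lambda)$ for a unique holomorphic $\lambda$ that is negligibly close to $2\partial y$. In particular the discriminant is nonzero for large $|z|$. The form $\lambda-\lambda_0$ has at most a simple pole on a finite cover of the end. Its residue is imaginary, because $y-y_0$ is bounded.
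\end{proof}

\section{Mapping of moduli spaces}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first assertion consists of Theorem \ref{thm:exist}, Proposition \ref{prop:flats} and Theorem \ref{thm:positive}. The last is Proposition \ref{prop:connected}. We saw in Section \ref{sec:forward} that $\bS$ is continuous.

\boldpoint{A continuous left inverse.}
Send a positive polygon $P$ to the differentials of $f_P$. By Theorem \ref{thm:dirichlet} and Proposition \ref{prop:principal}, this is a continuous map $\cP(q_0)\to\cH(q_0)$. The Hitchin map of $q$ lies at bounded distance from the model of its polygon $P$, so it equals $f_P$. Hence this map is a left inverse of $\bS$.

The image of $\bS$ is the set of $P$ for which $f_P$ is a Hitchin map. It is nonempty, and $\cP(q_0)$ is connected. So it remains to show that the image is closed and open.

\boldpoint{The image is closed.}
Suppose that $P_k\to P$ and that each $f_{P_k}$ is a Hitchin map. Their differentials converge to those of $f_P$, which form a wild tuple $q$. By Theorem \ref{thm:exist}, their harmonic reductions converge to the one for $q$. Hence $f_P$ is the Hitchin map of $q$.

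\boldpoint{The image is open.}
Suppose that $P_k\to P$ and that $f_P$ is a Hitchin map. Let $q^k$ be the differentials of $f_{P_k}$. Choose a compact core $X_0$ whose complement consists of punctured disks that contain no zeros of the discriminants.

On $X_0$, the Higgs bundle of $f_{P_k}$ converges smoothly to that of $f_P$. So its Higgs field is everywhere regular for large $k$. Let $Z_k\to X$ be the space of pointwise isomorphisms from the Hitchin section for $q^k$ to the Higgs bundle of $f_{P_k}$. By \cite{KR}, this map is a local biholomorphism, and it is a finite covering over the ends.

The limiting space has a section. By the inverse function theorem, $Z_k$ has a continuous section over $X_0$ for large $k$. It extends over the ends, since each end retracts to a boundary circle of $X_0$. A continuous section of a local biholomorphism is holomorphic. So $f_{P_k}$ is a Hitchin map.
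\end{proof}

\section{Complements and questions}

\subsection{Arbitrary open surfaces}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We first show that a positive polygon has discrete and faithful holonomy when $\pi_1X$ is nonabelian. In this case the triangulation of Proposition \ref{prop:connected} has a triangle with three interior sides. Let $x,y,z$ be the vertices of a lift of it.

A nontrivial deck transformation $\gamma$ moves this triangle beyond one of its sides, say $xy$. In a suitable frame for that side, $F(z)$ lies in the open set $U_{>0}B^-$, while $\rho(\gamma)F(z)$ lies in the closure of the disjoint open set $U_{>0}^{-1}B^-$. So $\rho(\gamma)$ avoids a fixed neighborhood of the identity.

Now exhaust $Y$ by compact $\pi_1$-injective subsurfaces $Y_k$. Embed $Y_k$ in a closed Riemann surface by attaching disks, and puncture each disk. By Runge's theorem, the given tuple $q$ is uniformly approximated on $Y_k$ by meromorphic tuples with poles at these punctures. Adding a small quadratic differential with poles of high order makes them wild.

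By Theorem \ref{thm:positive}, their holonomies $\rho_k$ are discrete and faithful on $\pi_1Y_k$. The compactness argument in Theorem \ref{thm:exist} uses only that the discriminant has isolated zeros. So a subsequence of their Hitchin maps converges to a Hitchin map for $q$, with holonomy $\rho=\lim\rho_k$.

Fix noncommuting elements $\gamma_1,\gamma_2$ of the free group $\pi_1Y$. For $\gamma\neq1$, the elements $\gamma$, $\gamma_1\gamma\gamma_1^{-1}$ and $\gamma_2\gamma\gamma_2^{-1}$ generate a nonabelian free group. If $\rho(\gamma)$ were close enough to the identity, their images under $\rho_k$ would lie in a Zassenhaus neighborhood for large $k$. They would then generate a nilpotent group, which is impossible.
\end{proof}

\subsection{Small slopes}
Positivity was proved for every wild tuple. The constant $2^{\dim G}$ is needed only for the parameterization on $\C$ with several slopes, and it comes from the crude count in Lemma \ref{lem:osc}. We expect that slopes greater than $1$ suffice. We have also not treated punctures at which some root has slope zero.

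\subsection{Minimal surfaces}
A Hitchin map is conformal exactly when $q_1=0$. By Theorem \ref{thm:A}, every Hitchin minimal surface with wild differentials is asymptotic to a positive polygon. When the differentials are admissible, the surface is determined by that polygon, its conformal structure and its principal parts. The converse would be the analogue of the Cheng--Yau theorem used in \cite{DW}, and we do not prove it.

\begin{question}
Suppose that $q_0$ is admissible and has no quadratic term. Does every polygon in $\cP(q_0)$ bound a Hitchin minimal surface, if the conformal structure and the principal parts are allowed to vary?
\end{question}

\appendix

\section{ODE asymptotics}

The following is a form of Levinson's theorem.

\begin{lem}\label{lem:ode}
Let $\Phi:[0,\infty)\to G$ satisfy $\Phi^{-1}\Phi'=x(t)+\Theta(t)$, where $x(t)$ lies in a chamber $\fc$ and $\Theta$ is integrable. There is a unique flag $F$ with $\Phi(t)^{-1}F\to B_\fc$. Whenever $\varepsilon(t)=\int_t^\infty|\Theta|$ is small enough,
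$$\operatorname{dist}(\Phi(t)^{-1}F,B_\fc)\leq C\varepsilon(t),$$
with constants that depend only on $G$. If such paths $\Phi_k$ converge pointwise to $\Phi$, and $\limsup_k\varepsilon_k(t)\to0$ as $t\to\infty$, then $F_k\to F$.
\end{lem}

\begin{proof}
Near $B_\fc$ write $\Phi^{-1}F=\exp(\sum\xi_\alpha e_{-\alpha})B_\fc$, where $\alpha$ runs over the roots that are positive on $\fc$. The condition that $F$ be constant is
$$\xi_\alpha'=\alpha(x)\xi_\alpha+V_\alpha(t,\xi).$$
Here $V$ and its Lipschitz constant are $O(|\Theta(t)|)$ for $|\xi|\leq1$. A solution tends to zero if and only if
$$\xi_\alpha(t)=-\int_t^\infty\exp\Big(-\int_t^s\alpha(x)\Big)V_\alpha(s,\xi(s))\,ds .$$
The exponential factor is at most $1$. So the right side defines a contraction on $[t,\infty)$ when $\varepsilon(t)$ is small. This gives existence, uniqueness and the estimate. For the last assertion, the estimate shows that any limit $F'$ of the $F_k$ satisfies $\Phi(t)^{-1}F'\to B_\fc$.
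\end{proof}

\end{document}
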